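# Convergence of zero-range processes with random rates in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zero-range process on $\mathbb Z^d$ in which a site $x$ holding $k$ particles sends one of them to $y$ at rate $\lambda_xg(k)p(y-x)$. Here $g$ is bounded and nondecreasing, $p$ has finite range, and the $\lambda_x$ are i.i.d. in $(c,1]$. The process has product invariant measures $\nu_{\lambda,v}$, $0\le v\le c$. We determine its limit from every translation invariant initial law, in every dimension, with or without drift. For almost every environment and almost every initial configuration, the process converges to the product measure with the initial density if that density is subcritical, and to the maximal measure $\nu_{\lambda,c}$ otherwise. No moment, mixing or convexity assumption is needed. We also give a deterministic condition on the initial configuration that implies the same conclusion.

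## 1. Introduction

Particles of the zero-range process jump between the sites of $\mathbb Z^d$, at a rate that depends on the occupation of the departure site. If the rates are bounded and multiplied by random factors, slow sites limit the flux that the system can carry. The densities of the product invariant measures then have a maximum, the critical density, which may be finite. One expects a subcritical system to converge to the product measure with its own density. A supercritical system should lose its excess mass to remote slow sites and converge to the maximal measure. We prove both statements for all translation invariant initial laws.

The phase transition was found by Benjamini, Ferrari and Landim [7] and Evans [13]. Andjel, Ferrari, Guiol and Landim [1] proved convergence to the maximal measure for totally asymmetric nearest-neighbor jumps on $\mathbb Z$ and constant $g$. Ferrari and Sisko [14] showed in any dimension that limit points are dominated by the maximal measure, for initial configurations of subexponential growth. This gives convergence when the initial law already dominates the maximal measure. Bahadoran, Mountford, Ravishankar and Saada [3] removed the growth condition. For nearest-neighbor jumps on $\mathbb Z$ with drift, they also identified the domain of attraction of the maximal measure under a convexity assumption [2, 3]. They relaxed that assumption, and treated subcritical densities, for configurations with a density to the left of the origin [4]. Their criterion fails for longer jumps [2]; see [5] for a survey. To our knowledge, convergence under a density assumption was open for $d\ge2$ and for jumps that are not nearest-neighbor.

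We borrow several ideas. Stacks of instructions come from Diaconis and Fulton [11], and we use them to run a version of the particle–hole model of [8]. We use the forward–backward martingales of Lyons and Zheng [19] and the doubling of variables of Crandall and Lions [9]. Section 4 adapts Tartar's compensated compactness [20], in a form close to the interaction identity of [15], and Dafermos' backward characteristics [10]. Obtaining domination by giving up a little density is known as sprinkling; see [6] for the zero-range process.

The model, the theorems and the plan of the paper are in Section 2.

## 2. Results

Let $d\ge1$, $\mathbb N=\{0,1,\dots\}$ and $\mathcal X=\mathbb N^{\mathbb Z^d}$, and let $\|x\|$ be the sup-norm. Let $p$ be a probability on $\mathbb Z^d$ whose support is finite and generates $\mathbb Z^d$ as a group. This includes all irreducible finite range kernels, and also totally asymmetric ones. Let $g:\mathbb N\to[0,1]$ be nondecreasing, with $0=g(0)<g(1)$ and $\lim g(k)=1$. The *environment* $\lambda=\{\lambda_x\}$ is i.i.d. in $(c,1]$, with law $\mathcal P$ and expectation $\mathcal E$. Here $c>0$ is the infimum of the support of $\lambda_0$.

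The process $\eta_t$ has semigroup $S_\lambda(t)$ and generator
$$L_\lambda\Psi(\eta)=\sum_{x,y}\lambda_xg(\eta(x))\,p(y-x)\,[\Psi(\eta-\delta_x+\delta_y)-\Psi(\eta)].$$
It is attractive: $S_\lambda(t)$ preserves the stochastic order.

For $0\le u<1$ let
$$\pi_u(k)=\frac{u^k}{Z(u)\,g(1)\cdots g(k)},\qquad k\in\mathbb N,$$
where $Z(u)$ normalizes, and let $R(u)=uZ'(u)/Z(u)$ be the mean of $\pi_u$. For $0\le v\le c$ the measure $\nu_{\lambda,v}=\bigotimes_x\pi_{v/\lambda_x}$ is invariant. It is increasing and weakly continuous in $v$. Put
$$\rho_x(v)=R(v/\lambda_x),\qquad \rho(v)=\mathcal E\rho_0(v).$$
The critical density is $\rho(c)\le\infty$. For $D\in[0,\infty]$ let $v(D)=\rho^{-1}(D)$ if $D<\rho(c)$, and $v(D)=c$ otherwise.

We will use two facts:
$$R'\ge1,\qquad \rho'\text{ is constant on no subinterval of }[0,c).\tag{1}$$
Under $\pi_u$ we have $\operatorname{Cov}(g(k),k)=u$, $\operatorname{Var}g(k)\le\pi_u[g]=u$ and $\operatorname{Var}k=uR'(u)$. So Cauchy–Schwarz gives the first fact. For the second, $R$ is analytic and unbounded on $[0,1)$, hence not affine. The function $\rho$ is analytic on $[0,c)$, and its Taylor coefficients at $0$ are those of $R$ multiplied by $\mathcal E\lambda_0^{-n}$.

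Under a translation invariant law, the density
$$D(\eta)=\lim_n(2n+1)^{-d}\sum_{\|x\|\le n}\eta(x)\in[0,\infty]$$
exists almost surely.

**Theorem 1.** *For $\mathcal P$-almost every $\lambda$ the following holds. For every translation invariant probability $\mu$ on $\mathcal X$ and $\mu$-almost every $\eta$,*
$$\lim_{t\to\infty}\delta_\eta S_\lambda(t)=\nu_{\lambda,v(D(\eta))}\quad\text{weakly}.$$
*In particular $\mu S_\lambda(t)\to\int\nu_{\lambda,v(D(\eta))}\,\mu(d\eta)$, and this limit is $\nu_{\lambda,c}$ if and only if $D(\eta)\ge\rho(c)$ $\mu$-a.s.*

So when $\rho(c)<D(\eta)$, the mass that escapes is exactly the excess over $\rho(c)$.

We deduce Theorem 1 from a statement about individual configurations. Let
$$P(x,y)=p(x-y),\qquad \Delta=P-I,\qquad Q_T=(I-T\Delta)^{-1}.$$
Thus $\Delta$ generates the reversed random walk, and $Q_T$ is its transition kernel at an exponential time of mean $T$.

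A configuration $\eta$ of at most polynomial growth has *upstream density* $D\in[0,\infty)$ if there is $a\in(0,1]$ with the following property. For every $\varepsilon>0$ and all large $T$ one can write
$$\eta=D+\Delta h+f,\qquad \|h\|_\infty\le\varepsilon T,\qquad \max_{\|y\|\le T^a}Q_T|f|(y)\le\varepsilon.\tag{2}$$
For example, by (4) and (6) below, this holds for a bounded configuration whose averages over large cubes are uniformly close to $D$.

**Theorem 2.** *For $\mathcal P$-almost every $\lambda$ and every $\eta$ with an upstream density $D$, the law $\delta_\eta S_\lambda(t)$ converges weakly to $\nu_{\lambda,v(D)}$.*

The exceptional set does not depend on $\eta$, so the initial configuration may depend on the environment. Condition (2) is sufficient. We do not characterize the domains of attraction among all deterministic configurations.

We use the upper bound of [3, Theorem 2.1 and Corollary 2.1]. For $\mathcal P$-almost every $\lambda$, every $\eta\in\mathcal X$ and every bounded increasing local $\Psi$,
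$$\limsup_{t\to\infty}S_\lambda(t)\Psi(\eta)\le\nu_{\lambda,c}[\Psi].\tag{3}$$

**Sketch of proof.** The *odometer* counts the jumps made from each site. Up to time $T$ it stays within $CT^{0.99}$ of the solution of a deterministic equation, whatever the initial configuration. That equation is regularizing, because of (1): if its flux is close to $v$ on average over a time $T$, then it is close to $v$ pointwise.

Applying these two facts alternately, on shorter and shorter time scales, we control the density in boxes whose side is an arbitrarily small power of $t$. Such boxes equilibrate quickly. We alternate entropy dissipation with the removal of a few particles from each box. After finitely many rounds the total relative entropy is close to zero, which gives a lower bound by a product measure. Adding particles gives the upper bound.

Section 3 states the two estimates on a torus from which the theorems follow, and proves the theorems. Section 4 treats the deterministic equation. Section 5 compares it with the process and proves the first estimate. Section 6 proves the second.

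## 3. The process on a torus

Let $\mathbb T_N$ be $[-N/2,N/2)^d\cap\mathbb Z^d$ with periodic boundary conditions, carrying the restriction of $\lambda$. We keep the same notation on the torus. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-m})$ for every $m$, uniformly in the initial configuration and the other data allowed in the statement.

Rates and jumps are bounded. So the usual count of paths in the Harris construction couples the processes on $\mathbb Z^d$ and on $\mathbb T_N$ so that, w.o.p., they agree on $\{\|x\|\le N/4\}$ up to time $C\sqrt N$. We call this *finite propagation*.

A *$K$-box* is a product of intervals with lengths in $[K,2K]$. We write $f_B$ for the average of $f$ over $B$. On $\mathbb Z^d$, and on $\mathbb T_N$ for $1\le S\le N$,
$$f=Q_Sf-S\Delta Q_Sf,\qquad Q_SQ_{S'}\le2Q_{S'}\quad(S\le S'/2),\tag{4}$$
$$\sum_y|Q_S(x,y+z)-Q_S(x,y)|\le C\|z\|S^{-1/2},\qquad Q_S(x,y)\le CS^{-1/2}.\tag{5}$$
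The inequality in (4) follows from $S'Q_{S'}-SQ_S=(S'-S)Q_SQ_{S'}$.

For (5), the displacement of the walk at time $s$ is $-\sum_zz\Pi_z$, with independent Poisson variables $\Pi_z$ of means $sp(z)$. Adding $1$ to some $\Pi_z$ changes its law by $O(s^{-1/2})$ in total variation. This gives the first bound, and summing along a line gives the second.

By (5), for any partition into $K$-boxes,
$$\|Q_Sf\|_\infty\le\sup_B|f_B|+CKS^{-1/2}\|f\|_\infty.\tag{6}$$

Hoeffding's inequality and Borel–Cantelli give the following for $\mathcal P$-almost every $\lambda$. For every $a>0$ and continuous $G$ on $[c,1]$, as $N\to\infty$,
$$G(\lambda)_B\to\mathcal EG(\lambda_0),\qquad Q_S[G(\lambda)](x)\to\mathcal EG(\lambda_0),\tag{7}$$
uniformly over $K$-boxes $B\subset\mathbb T_N$, sites $x$, and $K,S\in[N^a,N]$. The second limit follows from the first and (6). The convergence is uniform over compact families of functions $G$. From now on we fix $\lambda$ satisfying (3) and (7).

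The first estimate controls the density in small boxes.

**Proposition 1.** *Given $v\in(0,c)$ and $a,\varepsilon>0$, there is $\delta>0$ with the following property. Let $N^a\le K\le T\le N/4$, and let $\eta_0=\rho(v)+\Delta h+f$ on $\mathbb T_N$ with $\|h\|_\infty\le\delta T$. Then w.o.p.*
$$|(\eta_T)_B-\rho(v)|\le\varepsilon$$
*for every $K$-box $B$ on which $Q_{4T}|f|\le\delta$.*

The second turns this control into domination. Put $J=4d+2$. For each $n$ fix a partition $\mathcal B_n$ of $\mathbb T_n$ into $K$-boxes, with $K=\lfloor n^{1/(50d)}\rfloor$.

**Proposition 2.** *Given distinct $v,v'\in(0,c)$, there is $\kappa>0$ with the following property. Let $\eta$ be a configuration on $\mathbb T_n$ with $|\eta_B-\rho(v)|\le\kappa$ for all $B\in\mathcal B_n$, and let $\Psi$ be increasing with values in $[0,1]$. Then, uniformly in $\eta$ and $\Psi$ as $n\to\infty$,*
$$S_\lambda(J\sqrt n)\Psi(\eta)\ge\nu_{\lambda,v'}[\Psi]-o(1)\quad\text{if }v'<v,$$
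$$S_\lambda(J\sqrt n)\Psi(\eta)\le\nu_{\lambda,v'}[\Psi]+o(1)\quad\text{if }v'>v.$$

*Proof of Theorem 2.* First let $D=\rho(v)$ with $0<v<c$. Fix $v'\neq v$ in $(0,c)$ and take $\kappa$ from Proposition 2. With $a$ as in (2), put
$$n=\lfloor t^{a/2}\rfloor,\qquad T=t-J\sqrt n,\qquad N=\lceil t^2\rceil.$$
Take the decomposition (2) with $4T$ in place of $T$, and restrict $\eta$ and $h$ to $\mathbb T_N$. This changes $Q_{4T}|f|(y)$ by $o(1)$ for $\|y\|\le n$. Indeed, $f$ is bounded by a power of $N$ on the torus, and the walk travels a distance $N/4$ with probability at most $Ce^{-t/C}$.

By Proposition 1 and finite propagation, with probability tending to one $|(\eta_T)_B-\rho(v)|\le\kappa$ for all $B\in\mathcal B_n$. Apply the Markov property at time $T$, finite propagation on $\mathbb T_n$, and Proposition 2. Then let $v'\uparrow v$ and $v'\downarrow v$. We get $S_\lambda(t)\Psi(\eta)\to\nu_{\lambda,v}[\Psi]$ for all bounded increasing local $\Psi$, which implies weak convergence.

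For the other values of $D$, let $U_x$ be i.i.d. uniform on $[0,1)$, and set
$$\eta'(x)=\lfloor q\eta(x)+q'+U_x\rfloor,\qquad q,q'\ge0.$$
The variables $e=\eta'-q\eta-q'$ are independent, centered and bounded by $1$. By (5), Hoeffding's inequality and Borel–Cantelli, $\max_{\|y\|\le S^6}|Q_Se(y)|\to0$ a.s. along integer $S$. So (4), with $S=\lfloor\sqrt T\rfloor$, shows that $\eta'$ a.s. has upstream density $qD+q'$.

If $D\ge\rho(c)$, take $q=\rho(v)/D$ and $q'=0$. Then $\eta'\le\eta$, so $\liminf S_\lambda(t)\Psi(\eta)\ge\nu_{\lambda,v}[\Psi]$. Let $v\uparrow c$ and use (3). If $D=0$, take $q=1$ and $q'=\rho(v)$. Then $\eta'\ge\eta$, and we let $v\downarrow0$. $\square$

*Proof of Theorem 1.* By ergodic decomposition we may assume that $\mu$ is ergodic, with mean $D$. Suppose first that $D<\infty$. We show that $\mu$-almost every $\eta$ has upstream density $D$.

Borel–Cantelli gives $\eta(x)=O((1+\|x\|)^{d+1})$ a.s. We apply Hopf's ergodic theorem [17] to the Markov operator induced by $P$. Its invariant functions are translation invariant, since the support of $p$ generates $\mathbb Z^d$. So for every integrable stationary field $f$ built from $\eta$, we have $Q_Tf(0)\to\mu[f(0)]$ a.s. and in $L^1$.

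By (4), $\eta=D+\Delta h+f$ with
$$h=-\ell Q_\ell(\eta\wedge M),\qquad f=(\eta-M)^++Q_\ell(\eta\wedge M)-D.$$
The function $h$ is bounded. Taking $M$ and then $\ell$ large makes $\mu|f(0)|$, and hence $\lim_TQ_T|f|(0)$, as small as we wish. It remains to prove that, for $a=1/(3d+7)$,
$$\max_{\|y\|\le T^a}Q_T|f|(y)\le2Q_T|f|(0)+o(1).\tag{8}$$

Write $Q_T=\int_0^\infty T^{-1}e^{-s/T}e^{s\Delta}\,ds$. The times $s\le T^{3a}$ contribute $O(T^{3a(d+2)-1})=o(1)$, by the growth bound. For $s>T^{3a}$, write $y=\sum_zk_zz$ over the support of $p$, with integers $|k_z|\le Cs^{1/3}$. Starting the walk at $y$ instead of $0$ amounts to replacing $\Pi_z$ by $\Pi_z-k_z$. On the range $|\Pi_z-sp(z)|\le s^{0.6}$, this changes the Poisson weights by a factor $\exp O(s^{-1/15})$. The complementary range contributes $o(1)$, again by the growth bound. This proves (8), and Theorem 2 applies.

If $D=\infty$, apply this result to $\eta\wedge M\le\eta$, let $M\to\infty$, and use (3). The last assertions of the theorem follow by dominated convergence and strict monotonicity in $v$. $\square$

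## 4. The mean-field equation

By (1), $\rho_x$ maps $[0,\lambda_x)$ onto $[0,\infty)$, and its inverse is $1$-Lipschitz. Given a configuration $\eta$ on $\mathbb T_N$, let $\bar u$ solve
$$\partial_s\bar u_s(x)=\phi_s(x):=\rho_x^{-1}(\varrho_s(x)),\qquad \varrho_s=\eta+\Delta\bar u_s,\qquad \bar u_0=0.\tag{9}$$
The solution is global, $\varrho\ge0$, and $0\le\phi_s(x)<\lambda_x$. Moreover
$$\partial_s\varrho=\Delta\phi,\qquad \partial_s\phi=\alpha\,\Delta\phi,\qquad \alpha_s(x):=1/\rho_x'(\phi_s(x))\in(0,1].$$
Given $v$ and $T$, put
$$W(x)=T^{-1}\sup_{s\le T}|\bar u_s(x)-vs|.$$

**Proposition 3.** *Given $v\in(0,c)$ and $a,\varepsilon>0$, there is $C$ such that, for all large $N$, all $T\in[N^a,N]$ and all $\eta$,*
$$|\phi_s(x)-v|\le\varepsilon+C\,\big(W(x)+Q_TW(x)\big),\qquad x\in\mathbb T_N,\quad s\in[T/3,2T/3].$$

*Proof.* Since $|\phi-v|\le1$, it suffices to take a sequence of data with $N\to\infty$ and $W(x_0)+Q_TW(x_0)\to0$, together with times $s_*\in[T/3,2T/3]$, and to show that $\phi_{s_*}(x_0)\to v$. Write $\langle G\rangle=Q_TG(x_0)$. By (4),
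$$\langle\Delta G\rangle=(\langle G\rangle-G(x_0))/T.\tag{10}$$

*Entropies.* Fix $\bar v\in(v,c)$ and let $\hat\phi=\phi\wedge\bar v$. Call $F$ *admissible* if it has a Lipschitz derivative on $[0,\infty)$ and is constant on $[\bar v,\infty)$. For such $F$ define
$$E^F_x(\phi)=\int_v^\phi F'(j)\rho_x'(j)\,dj.$$
Then $|E^F_x(\phi)|\le C|\hat\phi-v|$. Writing $E^F_s(x)=E^F_x(\phi_s(x))$, we have
$$\partial_sE^F=\Delta F(\phi)-m^F,\tag{11}$$
where
$$m^F(x)=\sum_yP(x,y)\big[F(\phi(y))-F(\phi(x))-F'(\phi(x))(\phi(y)-\phi(x))\big].$$
Let $F_0(j)=\frac12((\bar v-j)^+)^2$ and $m=m^{F_0}$. Taylor's formula gives
$$|m^F|\le\|F''\|_\infty\,m,\qquad \sum_yP(x,y)(\hat\phi(y)-\hat\phi(x))^2\le2m(x).\tag{12}$$
By (10) and (11), for $0\le s_1<s_2\le T$,
$$\int_{s_1}^{s_2}\langle m_s\rangle ds=\langle E^{F_0}_{s_1}-E^{F_0}_{s_2}\rangle+\frac1T\int_{s_1}^{s_2}\big[\langle F_0(\phi_s)\rangle-F_0(\phi_s(x_0))\big]ds\le C.\tag{13}$$

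*Averaging the environment.* Let $\beta(\lambda_x,j)$ be continuous, uniformly Lipschitz in a parameter $j$ ranging over a compact set, and such that $\mathcal E\beta(\lambda_0,j)=0$. Put $S=T^{1/4}$ and $G(x,j)=S\,Q_S[\beta(\lambda_\cdot,j)](x)$. Both $G$ and its Lipschitz constant in $j$ are $O(S)$. By (4) and (7), for any function $j(x)$,
$$\beta(\lambda_x,j(x))=-\Delta[G(\cdot,j(\cdot))](x)+O\Big(S\sum_yP(x,y)|j(y)-j(x)|\Big)+o(1).\tag{14}$$

*Step 1: $\hat\phi$ is close to $v$ on average.* Take admissible $F_1,F_2$ with
$$F_1'(j)=(\bar v-j)^+\rho'(j),\qquad F_2'(j)=(\bar v-j)^+.$$
For $j,j'\in[0,\bar v]$ let
$$\mathcal T_x(j,j')=[E_x^{F_1}][F_2]-[E_x^{F_2}][F_1],$$
where brackets denote increments from $j$ to $j'$. The average of $\mathcal T_x$ over $\lambda_x$ is
$$\overline{\mathcal T}(j,j')=\frac12\int_j^{j'}\!\!\int_j^{j'}(\bar v-i)(\bar v-i')\big(\rho'(i)-\rho'(i')\big)^2\,di\,di'.$$
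This function is continuous, and by (1) it is positive for $j\ne j'$.

Let $0<\theta\le1/8$ and $0\le\ell\le\theta T$. Put $A_i(s)=\int_s^{s+\ell}F_i(\phi_r)\,dr$, and use a dot for $\partial_s$. By (11) and (12),
$$\mathcal T_x(\hat\phi_s,\hat\phi_{s+\ell})=\dot A_2\,\Delta A_1-\dot A_1\,\Delta A_2+O\Big(\int_s^{s+\ell}m_r\,dr\Big).$$
With $\Gamma(f,f')(x)=\sum_yP(x,y)(f(y)-f(x))(f'(y)-f'(x))$, the product rule gives
$$\dot A_2\,\Delta A_1-\dot A_1\,\Delta A_2=\partial_s(A_2\,\Delta A_1)-\Delta(A_2\dot A_1)+\Gamma(A_2,\dot A_1).$$
Apply $\langle\cdot\rangle$ and integrate over $s\in[0,T-\ell]$. Each term contributes $O(\ell)$:

- For the first, $|A_2|\le C\ell$, and $\langle|\Delta A_1|\rangle\le C$ by (11)–(13).
- For the second, use (10) and $|A_2\dot A_1|\le C\ell$.
- For the third, $|\Gamma(A_2,\dot A_1)|\le C\int_s^{s+\ell}(m_r+m_s+m_{s+\ell})\,dr$ by (12). Now use (13), which also handles the error term.

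By (14), together with (10), (12), (13) and Cauchy–Schwarz, replacing $\mathcal T_x$ by $\overline{\mathcal T}$ costs $O(S\sqrt T)+o(T)=o(T)$. Hence, uniformly in $\ell\le\theta T$,
$$\frac1T\int_0^{T-\ell}\langle\overline{\mathcal T}(\hat\phi_s,\hat\phi_{s+\ell})\rangle\,ds\le C\theta+o(1).\tag{15}$$

The average of $\phi$ over $[s,s+\theta T]$ is within $2W/\theta$ of $v$. Also $\hat\phi\le\phi$, and if $\hat\phi_s\le v$ then
$$\phi_{s+\ell}-\hat\phi_s\le|\hat\phi_{s+\ell}-\hat\phi_s|/(\bar v-v).$$
Therefore
$$|\hat\phi_s-v|\le\frac{2W}\theta+\frac{C}{\theta T}\int_0^{\theta T}|\hat\phi_{s+\ell}-\hat\phi_s|\,d\ell.$$
For every $\gamma>0$ there is $C_\gamma$ with $|j-j'|\le\gamma+C_\gamma\overline{\mathcal T}(j,j')$. Use (15), pass to the limit along the sequence, and let $\theta\to0$ and then $\gamma\to0$. This yields
$$\int_0^{7T/8}\langle|\hat\phi_s-v|\rangle\,ds=o(T).\tag{16}$$

*Step 2: little entropy is dissipated.* By (16), choose $s_1\le T/4$ and $s_2\in[3T/4,7T/8]$ with $\langle|\hat\phi_{s_i}-v|\rangle\to0$. Insert this and (16) in the identity (13), and use $W(x_0)\to0$. We obtain
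$$\int_{s_1}^{s_2}\langle m_s\rangle ds+\frac1T\int_{s_1}^{s_2}\big[F_0(\phi_s)-F_0(v)-F_0'(v)(\phi_s-v)\big](x_0)\,ds\to0.$$
The bracket is at least $\frac12(\hat\phi_s-v)^2$. So
$$\int_{s_1}^{s_2}\langle m_s\rangle\,ds\to0,\qquad\int_{s_1}^{s_2}|\hat\phi_s(x_0)-v|\,ds=o(T).\tag{17}$$

*Step 3: the backward characteristic.* Let $Y$ start from $x_0$ at time $s_*$ and run backward in time to $s_1$, jumping from $x$ to $y$ at rate $\alpha_s(x)P(x,y)$. Write
$$I[G]=\mathbf E\int_{s_1}^{s_*}G_s(Y_s)\,ds.$$
Dynkin's formula reads
$$G_{s_*}(x_0)-\mathbf EG_{s_1}(Y_{s_1})=I[\partial_sG-\alpha\Delta G].\tag{18}$$
In particular $\phi_s(Y_s)$ is a martingale in reversed time. It takes values in $[0,1]$, so
$$I[\alpha\,\Gamma(\phi,\phi)]\le1.\tag{19}$$

Construct $Y$ by thinning a Poisson clock of rate one, taking its steps from an independent sequence. A Poisson variable of mean $T$ exceeds $i$ with probability at most $e\,(T/(1+T))^i$, and $\sum_i(T/(1+T))^iP^i=(1+T)Q_T$. So for $G\ge0$ independent of time,
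$$I[\alpha G]\le e(1+T)\langle G\rangle.\tag{20}$$

Let $F$ be admissible with $F(v)=0$. Apply (18) to $G_s=\int_{s_1}^sF(\phi_r)\,dr$. By (11),
$$\Delta G_s=E^F_s-E^F_{s_1}+\int_{s_1}^sm^F_r\,dr.$$
Using (12), (17), (20) and the choice of $s_1$, we get
$$I[F(\phi)-\alpha E^F]=o(T).\tag{21}$$

We apply (21) twice. Fix $\gamma>0$ with $2\gamma<\min(v,\bar v-v)$. Let $\chi\ge0$ be smooth, supported in $\{\gamma/2\le|j-v|\le\gamma\}$, and not identically zero on either side of $v$. First take
$$F(j)=\operatorname{sgn}(j-v)\,\chi(j)\,\rho''(j).$$
Integration by parts gives $F(\phi)-\alpha E^F=\alpha\,b_x(\phi)$, where $b_x(\phi)=\int_v^\phi F\rho_x''$. The average of $b_x$ over $\lambda_x$ is
$$\bar b(\phi)=\Big|\int_v^\phi\chi\,(\rho'')^2\Big|.$$
By (1), $\bar b$ is bounded below by a positive constant on $\{|\phi-v|\ge\gamma\}$.

Use (14) with $\beta=b_x-\bar b$ and $j=\phi_s$, and then (18) for the function $G(x,\phi_s(x))$. This function is $O(S)$, and its time derivative is $O(S\alpha|\Delta\phi|)$. With (19) and Cauchy–Schwarz we find
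$$I[\alpha(b-\bar b)(\phi)]=O(S\sqrt T)+o(T)=o(T).$$
So (21) implies $I[\alpha\mathbf 1\{|\phi-v|\ge\gamma\}]=o(T)$.

Next take a smooth $F$ with values in $[0,1]$, equal to $0$ for $|j-v|\le\gamma$ and to $1$ for $|j-v|\ge2\gamma$. Then $|E^F|\le C\mathbf 1\{|\phi-v|\ge\gamma\}$, so (21) gives $I[\mathbf 1\{|\phi-v|\ge2\gamma\}]=o(T)$.

Finally, $\phi_{s_*}(x_0)=\mathbf E\phi_s(Y_s)$ for all $s\in[s_1,s_*]$, and $s_*-s_1\ge T/12$. Averaging over $s$ gives $|\phi_{s_*}(x_0)-v|\le2\gamma+o(1)$. Since $\gamma$ is arbitrary, the proof is complete. $\square$

## 5. Construction and coupling

Give each site of $\mathbb T_N$ a Poisson clock of rate $2$ with marks uniform on $[0,2]$. Give it also a stack of i.i.d. *instructions* with law $p$. To *topple* $x$ is to move a particle from $x$ according to the first unused instruction there. The process topples $x$ when its clock rings with a mark smaller than $\lambda_xg(\eta(x))$. This construction also works for rates $\lambda_x\le2$.

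Let $u_s(x)$ be the number of topplings of $x$ up to time $s$. Until the proof of Proposition 1, we assume $N^a\le T\le N$ for some fixed $a>0$.

**Proposition 4.** *Let $\bar u$ solve (9) with $\eta=\eta_0$. Then w.o.p.*
$$\sup_{s\le T}\|u_s-\bar u_s\|_\infty\le CT^{0.99}.$$

The proof needs three lemmas. If each site $x$ is toppled $k(x)$ times, with negative occupations allowed, the configuration changes by $\Delta k+M$. Here $M$ is the number of arrivals minus $Pk$.

**Lemma 1.** *Suppose sites are toppled one at a time, each at most $2T$ times. Suppose each choice of a site depends only on the instructions already used and on independent randomness. Then w.o.p. $\|Q_TM\|_\infty\le T^{-1/5}$ at all stages.*

*Proof.* Fix $y$ and let $q=Q_T(y,\cdot)$. Pair the identity $q(I-T\Delta)=\delta_y$ with $q$. By (5),
$$\frac12\sum_{x,z}p(z)(q(x+z)-q(x))^2\le q(y)/T\le CT^{-3/2}.$$
The sequence $Q_TM(y)$ is a martingale. A toppling of $x$ changes it by at most $2\max_{p(z)>0}|q(x+z)-q(x)|$. The squares of these predictable bounds add up to at most $CT^{-1/2}$. The maximal Azuma inequality bounds the probability of failure at $y$ by $2\exp(-T^{1/10}/C)$. $\square$

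**Lemma 2.** *Let $\xi$ be the stationary process on $\mathbb T_N$ with rates $\lambda'_x\le2$ and law $\nu_{\lambda',w}$, where $w<\min\lambda'$. W.o.p., its odometer satisfies $|u^\xi_s(x)-ws|\le T^{0.93}$ for all $x$ and all $s\le T$.*

*Proof.* By monotonicity in $s$, it is enough to obtain a slightly better bound at a fixed time $s$. Put
$$r_t(x)=\lambda'_xg(\xi_t(x)),\qquad U=\int_0^sr_t\,dt.$$
The quantities $u^\xi_s-U$ and $\xi_s-\xi_0-\Delta U$ are values of martingales with unit jumps and bounded jump rates. So they are at most $T^{0.51}$ in absolute value, w.o.p.

The time reversal of $\xi$ is the stationary process with kernel $p(-\cdot)$. Hence the same bound holds for $\xi_0-\xi_s-\Delta^*U$, where $\Delta^*$ is the transpose of $\Delta$. Adding, $|\tilde\Delta U|\le T^{0.51}$ for $\tilde\Delta=(\Delta+\Delta^*)/2$.

Let $\tilde Q=(I-T^{1/3}\tilde\Delta)^{-1}$. By (4), $|U-\tilde QU|\le T^{0.85}$. At each time $t$ the variables $r_t(x)$ are independent and bounded, with mean $w$. By (5) for the symmetrized kernel and Hoeffding's inequality, $|\tilde Qr_t-w|\le T^{-0.08}$ w.o.p. By Fubini and Markov's inequality, w.o.p. this fails on a set of times of measure at most $1$. Thus $|\tilde QU-ws|\le T^{0.92}+2$. $\square$

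Put
$$\theta=T^{-1/100},\qquad\tau=\theta T,\qquad\sigma=\theta^4T,$$
so that $\theta\sigma=T^{0.95}$.

**Lemma 3.** *Let $\eta_0$, $h:\mathbb T_N\to[0,\infty)$ and $w\in[0,3/2]$ be deterministic.*

(a) *Suppose that $\eta_0+\Delta h\le\rho_x(w)+T^{-1/5}$ at every $x$ with $h(x)<4\sigma$ and $\lambda_x>w+3\theta$. Then w.o.p. $u_\sigma\le(w+6\theta)\sigma+h$.*

(b) *Suppose that $\lambda_x>w$ and $\eta_0-\Delta h\ge\rho_x(w)-T^{-1/5}$ at every $x$ with $h(x)<4\sigma$. Then w.o.p. $u_\sigma\ge(w-6\theta)\sigma-h$.*

*Proof.* Replacing $h$ by $h\wedge4\sigma$ preserves the hypotheses, so assume $h\le4\sigma$. In case (a) put $w'=w+3\theta$ and $\mathcal C=\{x:h(x)<4\sigma,\ \lambda_x>w'\}$. In case (b) put $w'=w-3\theta$, which we may assume positive, and $\mathcal C=\{x:h(x)<4\sigma\}$. Let $\xi$ be the stationary process of Lemma 2 with parameter $w'$, and with $\lambda'=\lambda$ on $\mathcal C$ and $\lambda'=2$ elsewhere.

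We treat both cases together, with the notation
$$\text{(a)}\quad(\zeta,\zeta')=(\eta,\xi),\quad X(x)=\xi_0(x)-\rho_x(w);$$
$$\text{(b)}\quad(\zeta,\zeta')=(\xi,\eta),\quad X(x)=\rho_x(w)-\xi_0(x).$$
The hypothesis says that $\zeta_0+\Delta h\le\zeta_0'-X+T^{-1/5}$ on $\mathcal C$.

*A margin in density.* For $x\in\mathcal C$ we claim that $\mathbb Ee^{-\theta X(x)}\le e^{-\theta^2}$. Let $z=w/\lambda_x$ and $z'=w'/\lambda_x$. In case (a), $z'e^{-\theta}\ge z+\theta$, so by (1)
$$\mathbb Ee^{-\theta\xi_0(x)}=\frac{Z(z'e^{-\theta})}{Z(z')}\le e^{-\theta R(z'e^{-\theta})}\le e^{-\theta(R(z)+\theta)}.$$
In case (b), $z'e^\theta\le z-\theta$, and in the same way $\mathbb Ee^{\theta\xi_0(x)}\le e^{\theta(R(z)-\theta)}$.

Set $V=X\wedge\theta^{-2}$ on $\mathcal C$, and $V=\theta$ elsewhere. These variables are independent and satisfy $\mathbb Ee^{-\theta V(x)}\le e^{-\theta^2/2}$. In particular $|V|\le\theta^{-2}$ w.o.p.

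Let $S=\sqrt T$, and let $q_*=CT^{-1/4}$ be the bound on $Q_S(x,y)$ from (5). Jensen's inequality gives
$$\mathbb E\exp\big(-\theta Q_SV(x)/q_*\big)\le\exp(-\theta^2/2q_*).$$
So $Q_SV\ge\theta/4$ everywhere, w.o.p. Put $h_1=h-SQ_SV$. By (4), w.o.p.
$$\zeta_0+\Delta h_1\le\zeta_0'-\theta/5\ \text{ on }\mathcal C,\qquad\|h_1-h\|_\infty\le T^{0.52}.\tag{22}$$

*Preliminary topplings.* Starting from $\zeta_0$, topple each $x\notin\mathcal C$ exactly $\lceil h(x)+\theta\sigma\rceil$ times. Then keep toppling sites $x\in\mathcal C$ whose occupation exceeds $\zeta_0'(x)$. Stop when there is no such site, or when some site has been toppled $\lfloor T\rfloor$ times.

Let $k$ count these topplings at any stage, and put $k_1=k-TQ_TM$. By (4), the current configuration is $\zeta_0+\Delta k_1+Q_TM$. At a site $x\in\mathcal C$ with $k(x)>0$ it is at least $\zeta_0'(x)$. By (22) and Lemma 1, $\Delta(k_1-h_1)>0$ at such a site.

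So $k_1-h_1$ attains its maximum at a site that is outside $\mathcal C$ or has $k=0$. At that site $k-h\le\theta\sigma+1$. As $\|k_1-k\|_\infty\le T^{4/5}$, it follows that w.o.p.
$$k\le h+2\theta\sigma\quad\text{everywhere}.\tag{23}$$
In particular the procedure ends with a configuration $\tilde\zeta$ satisfying $\tilde\zeta\le\zeta_0'$ on $\mathcal C$.

*The coupling.* The unused instructions are i.i.d. and independent of everything revealed so far. Run $\zeta'$ with these instructions, run $\zeta$ from $\zeta_0$ with the full stacks, and use the same marked clocks for both. We claim that w.o.p.
$$u^\zeta_s\le k+u^{\zeta'}_s\qquad\text{for all }s\le\sigma.\tag{24}$$

Outside $\mathcal C$ there are two possibilities. If $h(x)=4\sigma$, then w.o.p. $u^\zeta_\sigma(x)\le4\sigma$. Otherwise we are in case (a) and $\lambda_x\le w'$. Then w.o.p. $u^\zeta_s(x)\le w's+T^{0.93}$ for all $s\le\sigma$, and Lemma 2 and $k(x)\ge\theta\sigma$ give (24) at $x$.

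Suppose that (24) first fails at time $s$, at a site $x\in\mathcal C$. Just before $s$ there is equality at $x$, and the inequality holds elsewhere. Toppling $\zeta_0$ according to $k+u^{\zeta'}_{s-}$ produces $\tilde\zeta+\zeta'_{s-}-\zeta'_0$. Fewer topplings at other sites can only lower the occupation of $x$. Hence $\zeta_{s-}(x)\le\zeta'_{s-}(x)$. The two processes have the same rate function at $x$ and see the same mark, so $\zeta'$ also topples $x$ at time $s$. This is a contradiction.

Both conclusions now follow from (23), (24) and Lemma 2. $\square$

*Proof of Proposition 4.* We have $\eta_t=\eta_0+\Delta u_t+M_t$. By Lemma 1, w.o.p. $\|Q_TM_t\|_\infty\le T^{-1/5}$ for all $t\le T$.

*Upper bound.* Define
$$\psi_t(y)=\min_{s\ge0}\Big\{\bar u_s(y)+\frac{(t-s)^2}{2\tau}\Big\},\qquad\text{so that }0\le\psi_t\le\bar u_t.$$
At $t=2\tau$ we have $u_t\le\psi_t+4\tau$ w.o.p. We show that if $2\tau\le t\le T$ and $u_t\le\psi_t+b$, then w.o.p.
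$$u_{t+\sigma}\le\psi_{t+\sigma}+b+C\theta\sigma.\tag{25}$$
Iterating (25) and using monotonicity in time gives $u_s\le\bar u_s+C\theta T$ for all $s\le T$.

Fix $x$, and let $s^*$ be a minimizer for $\psi_{t+\sigma}(x)$. It is positive, because $\phi<1$ and $t\ge2\tau$. Hence
$$v^*:=(t+\sigma-s^*)/\tau=\phi_{s^*}(x)\in[0,1).$$
Put
$$\tilde\psi(y)=\min_{s\ge0}\Big\{\bar u_s(y)+\frac{(t-s)^2+(s-s^*)^2}{2\tau}\Big\},$$
and let $s(y)$ be a minimizer, which is again positive. Then
$$\phi_{s(y)}(y)=v^*-\frac\sigma\tau+\frac{2(s^*-s(y))}\tau,\qquad\Delta\tilde\psi(y)\le\Delta\bar u_{s(y)}(y).$$
The inequality holds because $s(y)$ is a competitor in the minimum at every other site. Let
$$h=\tilde\psi+b-u_t+TQ_TM_t+T^{4/5}.$$
Then $h(y)\ge\tilde\psi(y)-\psi_t(y)\ge(s(y)-s^*)^2/2\tau$.

If $h(y)<4\sigma$, it follows that $|s(y)-s^*|\le\theta\tau$, and so $\phi_{s(y)}(y)\le w:=v^*+2\theta$. If moreover $\lambda_y>w$, then (4) gives
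$$(\eta_t+\Delta h)(y)=(\eta_0+\Delta\tilde\psi+Q_TM_t)(y)\le\varrho_{s(y)}(y)+T^{-1/5}\le\rho_y(w)+T^{-1/5}.$$
By the Markov property at time $t$ and Lemma 3(a), w.o.p.
$$u_{t+\sigma}(x)\le\tilde\psi(x)+b+2T^{4/5}+(v^*+8\theta)\sigma.$$
Choosing $s=s^*$ in the definition of $\tilde\psi(x)$ gives $\tilde\psi(x)\le\psi_{t+\sigma}(x)-v^*\sigma+\sigma^2/2\tau$. This proves (25).

*Lower bound.* Define $\psi$ and $\tilde\psi$ with maxima instead of minima, and with the quadratic terms subtracted. Now $\bar u_t\le\psi_t\le t+\tau/2$, so $u_{2\tau}\ge\psi_{2\tau}-4\tau$. Suppose that $u_t\ge\psi_t-b$. We have $v^*=(s^*-t-\sigma)/\tau=\phi_{s^*}(x)$, and
$$\phi_{s(y)}(y)=v^*+\frac\sigma\tau+\frac{2(s(y)-s^*)}\tau,\qquad\Delta\tilde\psi(y)\ge\Delta\bar u_{s(y)}(y).$$
Take
$$h=u_t+b-\tilde\psi-TQ_TM_t+T^{4/5},\qquad w=(v^*-2\theta)^+.$$
As before $h(y)\ge(s(y)-s^*)^2/2\tau$. Where $h(y)<4\sigma$, we get $\lambda_y>\phi_{s(y)}(y)\ge w$ and $(\eta_t-\Delta h)(y)\ge\rho_y(w)-T^{-1/5}$.

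Also $\tilde\psi(x)\ge\psi_{t+\sigma}(x)-v^*\sigma-\sigma^2/2\tau$. So Lemma 3(b) gives $u_{t+\sigma}\ge\psi_{t+\sigma}-b-C\theta\sigma$ w.o.p., and we iterate. $\square$

*Proof of Proposition 1.* Put $\Theta=\delta+Q_{4T}|f|$. By (4), $Q_S\Theta\le2\Theta$ for $S\le2T$.

Apply (4) and (7) to $\rho_\cdot(v)-\rho(v)$, with $S=\sqrt T$. For large $N$ this gives
$$\eta_0=\rho_\cdot(v)+\Delta h'+f',\qquad\|h'\|_\infty\le2\delta T,\qquad Q_{4T}|f'|\le\Theta.$$
If $\bar u$ solves (9) from $\eta_0$, then $e_s=\bar u_s-vs+h'$ satisfies $\partial_se=\alpha'(\Delta e+f')$. Here $\alpha'\in[0,1]$ is a difference quotient of $\rho_x^{-1}$. The function
$$\|h'\|_\infty+4T\exp(s/4T)\,Q_{4T}|f'|$$
is a supersolution of this linear equation, and its negative is a subsolution. By the maximum principle,
$$|\bar u_s-vs|\le CT\,\Theta\qquad\text{for }s\le2T,\tag{26}$$
with $C$ independent of $\delta$.

Let $T_0=2T$ and $T_{i+1}=T_i^{0.995}$. Stop at the first index $i_*$ with $T_{i_*}\le\sqrt K$. Then $i_*$ is bounded in terms of $a$, and $T_{i_*}\ge N^{a/3}$ for large $N$.

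Let $I_i$ be the time interval of length $T_i$ centered at $T$. On $I_i$, solve (9) from the configuration of the process at the left endpoint of $I_i$. Call $\phi^i,\varrho^i,W_i$ the corresponding functions, with $W_i$ defined using $T_i$.

Apply Proposition 4 on $I_i$ and on $I_{i+1}$. W.o.p., at every site,
$$W_{i+1}\le\sup_{s\in I_{i+1}}|\phi^i_s-v|+CT_i^{-0.005}+CT_{i+1}^{-0.01}.$$
The interval $I_{i+1}$ lies in the middle third of $I_i$. Start from (26), and apply Proposition 3 and $Q_{T_i}\Theta\le2\Theta$ at each step. By induction on $i$, for every $\gamma>0$ there is $C_\gamma$, independent of $\delta$, such that w.o.p.
$$W_i\le\gamma+C_\gamma\Theta,\qquad\sup_{s\in I_i,\ |s-T|\le T_i/6}|\phi^i_s-v|\le\gamma+C_\gamma\Theta\qquad(i\le i_*).$$

On the boxes in the statement, $\Theta\le2\delta$. Choose $\gamma$ small and then $\delta$ small. Since $\varrho^{i_*}_T(x)=\rho_x(\phi^{i_*}_T(x))$, (7) gives $|(\varrho_T^{i_*})_B-\rho(v)|\le\varepsilon/2$.

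Finally, $\eta$ and $\varrho^{i_*}$ agree at the start of $I_{i_*}$. Their averages over $B$ change only through the boundary of $B$, so w.o.p. they change by $O(T_{i_*}/K)=o(1)$. Hence $|(\eta_T)_B-\rho(v)|\le\varepsilon$. $\square$

## 6. Entropy and thinning

We now work on $\mathbb T_n$ with the partition $\mathcal B_n$. Let $\mathbf N(\eta)$ be the vector of particle numbers in the boxes. For $v\in(0,c)$ and $\nu=\nu_{\lambda,v}$, the conditional law $\nu_{\mathbf n}=\nu(\,\cdot\mid\mathbf N=\mathbf n)$ does not depend on $v$. It is a product over boxes of *canonical measures*.

On any finite set of sites, the canonical measures increase stochastically with the number of particles. Indeed, they are the stationary laws of the zero-range process on the complete graph, which is attractive and irreducible.

The Dirichlet form of our process is
$$\mathcal D(G)=\frac v2\sum_{x,y}p(y-x)\,\|G_x-G_y\|^2_{L^2(\nu)},\qquad G_x(\eta)=G(\eta+\delta_x).$$
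We write $H(\cdot|\cdot)$ for relative entropy, and $\operatorname{Ent}_\pi f=\pi[f\log f]-\pi[f]\log\pi[f]$.

We use three standard facts about finite state spaces.

- Along a Markov chain with invariant measure $\nu$ and density $f_s$, the relative entropy decreases at rate at least $2\mathcal D(\sqrt{f_s})$ [16, Appendix 1].
- $\operatorname{Ent}_\pi G^2\le(2+\log(1/\min\pi))\operatorname{Var}_\pi G$ [12, Appendix].
- A reversible chain with a coupling that contracts a metric in mean at rate $1$ has spectral gap at least $1$ [18, Theorem 13.1].

**Lemma 4.** *Fix $C_0$, and sum over the vectors $\mathbf n$ whose entries are at most $C_0K^d$. For every finitely supported $G$,*
$$\sum_{\mathbf n}\nu(\mathbf N=\mathbf n)\operatorname{Ent}_{\nu_{\mathbf n}}G^2\le CK^{5d+1}\mathcal D(G).$$

*Proof.* By tensorization of entropy, it is enough to bound the sum over boxes of the averaged one-box entropies. Let $\pi$ be the canonical measure on a box $B$. Since $\min\pi\ge e^{-CK^d}$, we have $\operatorname{Ent}_\pi G^2\le CK^d\operatorname{Var}_\pi G$.

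Consider the chain that, for each pair $\{x,y\}\subset B$ at rate $1$, resamples $(\eta(x),\eta(y))$ given their sum. Two configurations $\eta+\delta_x$ and $\eta+\delta_y$ coalesce when the pair $\{x,y\}$ is resampled. For any other pair, monotonicity of the two-site canonical measures keeps them at most one particle move apart. By path coupling the spectral gap is at least $1$. Thus
$$\operatorname{Var}_\pi G\le\sum_{\{x,y\}\subset B}\pi[\operatorname{Var}_{xy}G],$$
where $\operatorname{Var}_{xy}$ is the variance under the resampling of the pair.

Given the sum $\ell\le C_0K^d$, the law $\bar\pi$ of $\eta(x)$ is log-concave, because $g$ is nondecreasing. It is therefore unimodal. Telescoping from the mode and using Cauchy–Schwarz,
$$\operatorname{Var}_{\bar\pi}G\le\ell^2\sum_j\min\{\bar\pi(j),\bar\pi(j+1)\}\,(G(j+1)-G(j))^2.$$
Since $\nu(\eta+\delta_x)\le\nu(\eta)/g(1)$, the left side of the lemma is at most
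$$CK^{3d}\sum_B\sum_{x,y\in B}\|G_x-G_y\|^2_{L^2(\nu)}.$$

Join $x$ to $y$ by a simple path of at most $CK$ steps in $\pm\operatorname{supp}p$. Each edge is used by at most $CK^{2d}$ pairs. The triangle inequality and Cauchy–Schwarz bound the double sum by $CK^{2d+1}\mathcal D(G)$. $\square$

*Proof of Proposition 2.* Suppose that $v'<v$. Choose $v=v_0>v_1>\dots>v_J=v'$, and let $\kappa$ be one third of the smallest difference $\rho(v_i)-\rho(v_{i+1})$. Put
$$\mathcal G_i=\{\eta:|\eta_B-\rho(v_i)|\le\kappa\text{ for all }B\in\mathcal B_n\},\qquad\nu^i=\nu_{\lambda,v_i},\qquad\tilde\nu^i=\nu^i(\,\cdot\mid\mathcal G_i).$$
By (7) and Chernoff's bound, for every fixed $\delta>0$,
$$\nu^i\big(|\eta_B-\rho(v_i)|\le\delta\text{ for all }B\in\mathcal B_n\big)\to1.\tag{27}$$

Define a thinning kernel $\mathsf K_i$ on $\mathcal G_i$ as follows. Given $\eta$, sample $\mathbf n'$ from the law of $\mathbf N$ under $\tilde\nu^{i+1}$. Necessarily $\mathbf n'\le\mathbf N(\eta)$. Then remove particles from $\eta$ according to a monotone coupling of $\nu_{\mathbf N(\eta)}$ and $\nu_{\mathbf n'}$. This kernel has three properties:

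- It only removes particles.
- Whatever its input, the output has the same law of $\mathbf N$ as $\tilde\nu^{i+1}$.
- It maps every mixture of measures $\nu_{\mathbf n}$ supported on $\mathcal G_i$ to $\tilde\nu^{i+1}$.

Let $\mu_1=\delta_\eta\mathsf K_0$. Every configuration of $\mathcal G_1$ has $\nu^1$-probability at least $e^{-Cn^d}$, so $H(\mu_1|\nu^1)\le Cn^d$.

Suppose that $\mu_i$ has been defined, with the same law of $\mathbf N$ as $\tilde\nu^i$, and write $H_i=H(\mu_i|\nu^i)$. By entropy dissipation there is $s_i\in[\sqrt n/2,\sqrt n]$ such that the density $f$ of $\mu_iS_\lambda(s_i)$ with respect to $\nu^i$ satisfies
$$\mathcal D(\sqrt f)\le H_i/\sqrt n.\tag{28}$$

We claim that $\mu_iS_\lambda(s_i)(\mathcal G_i)\to1$. Take $\delta$ from Proposition 1 for the parameter $v_i$ and $\varepsilon=\kappa$. By (27), with $\mu_i$-probability tending to one, $e=\eta_0-\rho(v_i)$ has all box averages at most $\delta/2$ in absolute value. Also $\|e\|_\infty\le CK^d$. With $S=n^{1/4}$, (6) gives
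$$\|Q_Se\|_\infty\le\delta/2+CK^{d+1}n^{-1/8}\le\delta.$$
So the decomposition $e=Q_Se-S\Delta Q_Se$ satisfies the hypotheses of Proposition 1 with $T=s_i$, at all sites. The claim follows.

Let $\mu_i'$ be $\mu_iS_\lambda(s_i)$ conditioned on $\mathcal G_i$. Let $\hat\mu_i$ be the mixture of the measures $\nu_{\mathbf n}$ that has the same law of $\mathbf N$ as $\mu_i'$. By Lemma 4, (28) and $K^{5d+1}\le n^{0.12}$,
$$H(\mu'_i|\hat\mu_i)\le CK^{5d+1}H_i/\sqrt n\le n^{-1/4}H_i.$$
Define $\mu_{i+1}=\mu_i'\mathsf K_i$. We have $\hat\mu_i\mathsf K_i=\tilde\nu^{i+1}$, and a Markov kernel does not increase relative entropy. Therefore
$$H_{i+1}=H(\mu_{i+1}|\tilde\nu^{i+1})-\log\nu^{i+1}(\mathcal G_{i+1})\le n^{-1/4}H_i+o(1).$$
Since $J-1=4d+1$, it follows that $H_J\to0$.

Each $\mu_{i+1}$ is dominated by $\mu'_i$, which is within $o(1)$ of $\mu_iS_\lambda(s_i)$ in total variation. Put $s=J\sqrt n-\sum_{i=1}^{J-1}s_i\ge0$. Attractiveness gives
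$$S_\lambda(J\sqrt n)\Psi(\eta)\ge\mu_JS_\lambda(s)[\Psi]-o(1).$$
Finally $H(\mu_JS_\lambda(s)|\nu^J)\le H_J\to0$, and Pinsker's inequality completes the proof for $v'<v$.

If $v'>v$, choose the $v_i$ increasing. The same monotone couplings then define kernels $\mathsf K_i$ that only add particles. The entropy estimates are unchanged and all dominations are reversed. $\square$
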